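\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introA}{Theorem~\ref{thm:product}}
\newtheorem*{introB}{Theorem~\ref{thm:segre}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dg}{\rightsquigarrow}
\newcommand{\up}[1]{\lceil #1\rceil}
\newcommand{\down}[1]{\lfloor #1\rfloor}

\title{Secant varieties of products and elliptic scrolls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the dimensions of higher secant varieties of Segre products by degenerating all factors but one to a scroll over an elliptic curve. Under explicit size conditions, we show that the product of an arbitrary non-defective variety of dimension at least two with three projective spaces is defective only when it is unbalanced. We also determine, in every characteristic, the dimensions of all secant varieties of a product of five or more projective spaces in a tensor space of dimension greater than $55000$. The results hold at every rank, and so they give the exact generic rank.
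\end{abstract}
\maketitle

\section{Introduction}

Let $X\subset\P^{N-1}$ be an irreducible variety of dimension $n-1$. Its $r$-th secant variety $\sigma_r(X)$ is the closure of the union of the linear spaces spanned by $r$ points of $X$. The affine cone over $\sigma_r(X)$ is expected to have dimension $\min(rn,N)$, and $X$ is \emph{defective} if this fails for some $r$. For a Segre product of projective spaces, $\sigma_r(X)$ consists of the tensors of border rank at most $r$. In statistics, secant varieties of Segre products describe mixtures of models with independent components.

Micha\l ek, Oeding and Zwiernik \cite{MOZ} covered the second secant variety of a Segre variety by normal toric varieties. Such a covering cannot exist for all $r$, because normality can fail for $r\geq5$ \cite{BI}. For large $r$ the first problem is to find the dimension.

There is one obvious source of defects. Let $X=Y\times\P^{c-1}$, where $Y\subset\P^{u-1}$ has dimension $m$, so that $N=uc$ and $n=m+c$. Then $\sigma_r(X)$ lies in the variety of $u\times c$ matrices of rank at most $r$, and this makes $X$ defective in the \emph{unbalanced} case $c>u-m+1$. We say that $X$ has \emph{only unbalanced defects} if the cone over $\sigma_r(X)$ has dimension
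\begin{equation}\label{eq:formula}
\begin{cases} r(u+c-r)&\text{for } u-m<r<\min(c,u),\\ \min(rn,N)&\text{for all other } r.\end{cases}
\end{equation}

Abo, Ottaviani and Peterson \cite{AOP} conjectured a complete list of defective Segre varieties. With five or more factors it contains only the unbalanced ones. Exact results include those of Strassen and Lickteig for certain three-way formats \cite{St,Li} and that of Catalisano, Geramita and Gimigliano for products of lines \cite{CGG}. Subgeneric ranks were checked by computer for $N\leq15000$ \cite{COV}, and all ranks were checked by a randomized numerical computation for $N\leq55000$ \cite{VVM}. The general bounds in \cite{AOP,Ge,ABGO,BC} leave an interval of ranks around $N/n$ undecided. For instance, Blomenhofer and Casarotti \cite{BC} settle the ranks with $|r-N/n|\geq n$. The undecided interval contains the generic rank.

Our approach replaces toric models by elliptic ones. If $Y$ is a scroll over an elliptic curve, the hyperplanes tangent to $Y\times\P^{c-1}$ at $r$ points are the homomorphisms between two vector bundles on the curve. When both bundles are semistable, the dimension of this space is determined by their slopes, so no divisibility condition on $r$ arises. Our main result applies this to products with an arbitrary variety. Here is a simplified form.

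\begin{introA}
Let $Z\subset\P^{e-1}$ be an irreducible nondegenerate complex variety of dimension $d\geq2$, with $e\geq8100$. Let $2\leq a\leq b\leq c$ and $b\geq\max(24,d)$, and put
\[X=Z\times\P^{a-1}\times\P^{b-1}\times\P^{c-1}.\]
If the tangent spaces of $Z$ at $\up{e/n}+3$ general points are independent, then $X$ has only unbalanced defects.
\end{introA}

The variety $Z$ need not be smooth, toric or homogeneous, and $e$ may be arbitrarily large compared with $b$ and $c$. The hypothesis concerns a secant variety of $Z$ that is in general far from filling its space. Thus an approximate statement about $Z$ gives an exact statement about $X$.

For products of projective spaces the method does not use generic smoothness, and it gives a classification in every characteristic.

\begin{introB}
Over any algebraically closed field, a Segre product of at least five projective spaces with $N>55000$ has only unbalanced defects.
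\end{introB}

The proof uses no computer, and the bound on $N$ is automatic for sixteen or more factors. Over $\C$ the remaining formats lie in the range of the numerical verification \cite{VVM}. We give no independent proof for those formats, and we do not settle the cases of three and four factors.

The splitting of factors that we use is due to \cite{AOP}. The closest precedent for Theorem~\ref{thm:scroll} is the work of Choe and Hitching \cite{CH}, who deduce non-defectivity of a Segre fibration over a curve from Hirschowitz's lemma on tensor products of general bundles. Step 3 in Section~\ref{sec:general} is a form of the Horace method, close to the cutting of diagrams in \cite{Du}.

The paper is organized as follows. Section~\ref{sec:tangent} fixes notation. Section~\ref{sec:scrolls} treats elliptic scrolls, and Section~\ref{sec:degen} constructs degenerations to them. In Section~\ref{sec:segre} we apply these to Segre varieties, and in Section~\ref{sec:transfer} we treat the formats that they do not reach. Section~\ref{sec:general} deals with arbitrary varieties. The ground field is algebraically closed, and it is $\C$ only in Section~\ref{sec:general}.

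\section{Tangent spaces and splitting}\label{sec:tangent}

We regard a variety $Y$ of dimension $m$ as a smooth irreducible variety with a $u$-dimensional space $U^*$ of sections of a line bundle. We freely pass to dense open subsets. The \emph{tangent space} $T_y\subset U$ is the annihilator of the sections that vanish to order two at $y$. We call $Y$ \emph{$r$-independent} if the tangent spaces at $r$ general points span a space of dimension $r(m+1)$.

In any characteristic, the dimension of this span is a lower bound for the dimension of the cone over $\sigma_r(Y)$. It can only drop when the points are specialized. We will often use that a general point of $Y$ lies outside any given proper subspace of $U$.

The tangent space of $X=Y\times\P(C)$ at $y\otimes v$ is $T_y\otimes v+y\otimes C$. We call $y\otimes C$ a \emph{fibre}, and we put $c=\dim C$.

\begin{lem}[cf.\ \cite{AOP}]\label{lem:split}
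Let $C=\bigoplus C_\gamma$, and consider points $y_i\otimes v_i$ with each $v_i$ in one of the summands. The sum of their tangent spaces is the direct sum of its parts in the \emph{layers} $U\otimes C_\gamma$. The part in a layer is spanned by the tangent spaces of $Y\times\P(C_\gamma)$ at the points of that layer and by the fibres $y_i\otimes C_\gamma$ of the other points. In particular:
\begin{enumerate}
\item if $Y$ is $j$-independent, $s\leq jc$ and $jm+s\leq u$, then $X$ is $s$-independent;
\item if $c>u-m$, then \eqref{eq:formula} holds.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim follows from the formula for the tangent space. Now take $\dim C_\gamma=1$. For (1), put at most $j$ points in each layer. For (2), let $r\leq\min(c,u)$ and put the points in distinct layers. The span then has dimension $r\min(u,m+r)+(c-r)r$. This equals the upper bound $\min(rn,r(u+c-r))$, and for $r=\min(c,u)$ it equals $N$.
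\end{proof}

From now on we may therefore assume $c\leq u-m$. It is enough to treat $r=\down{N/n}$ and $r=\up{N/n}$. For these two values, put $\mu=(u-r)/m$. The inequality $|rn-N|<n$ gives
\begin{equation}\label{eq:mu}
r\geq c,\qquad 1\leq\mu\leq\up{u/n},\qquad |r-\mu c|<n/m.
\end{equation}

\section{Elliptic scrolls}\label{sec:scrolls}

Let $\Gamma$ be an elliptic curve and let $\cA$ be a vector bundle of rank $m$ on it. The \emph{scroll} $S(\cA)$ is the bundle of rank one quotients of $\cA$, with $U^*=H^0(\cA)$. It has dimension $m$. We call it \emph{split} if $\cA$ is a sum of line bundles of positive degrees. These are the \emph{degrees} of the scroll, and their sum is $u$.

Given distinct points $z_i\in\Gamma$ and nonzero covectors $\lambda_i\in\cA_{z_i}^*$, the sections killed by all $\lambda_i$ form a subsheaf, called a \emph{modification} of $\cA$. We use two facts from \cite{At}. Semistable bundles exist for every rank and degree. A semistable bundle of integral slope $\ell$ is an iterated extension of line bundles of degree $\ell$.

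\begin{lem}\label{lem:modif}
Let $\cA$ be a sum of $m$ line bundles and put $\ell=\up{(\deg\cA-r)/m}$. Suppose that all summands have degree at least $\ell$, with equality for at most one. Then a general modification of $\cA$ at $r$ points is semistable.
\end{lem}
\begin{proof}
The modifications form an irreducible family and semistability is open, so one example is enough. By modifying the summands separately we obtain a sum of line bundles of degree $\ell$, and this sum is general up to a common twist. It remains to show that a general such sum has a semistable modification at any number $h$ of general points.

Take a semistable bundle of rank $m$ and degree $m\ell-h$. It is a modification at $h$ points of some bundle of degree $m\ell$. The stack of bundles of given rank and degree is irreducible, and in degree $m\ell$ its general member is a sum of distinct line bundles of degree $\ell$. The modification deforms together with the bundle and stays semistable.
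\end{proof}

\begin{thm}\label{thm:scroll}
Let $Y=S(\cA)$ be a split scroll, let $r\geq c$ and $h\geq0$, and put $\mu=(u-r-h)/m$. Suppose that all degrees of $Y$ are at least $\up\mu$, with equality for at most one. Then $r$ general tangent spaces and $h$ general fibres of $Y\times\P(C)$ span a space of dimension $\min(uc,\ r(m+c)+hc)$.
\end{thm}
\begin{proof}
A point of the product is a triple $(z,\lambda,v)$ with $\lambda\in\cA_z^*$ and $v\in C$. Choose local frames of $\cA$ and $C^*\otimes\cO$ in which $\lambda$ and $v$ are the first coordinates. A section of $\cA\otimes C^*$ is then a matrix of functions. It kills the tangent space exactly when its first row and first column vanish at $z$ and their common entry vanishes to order two. It kills the fibre exactly when its first row vanishes at $z$.

Hence the annihilator of our span is
\[H^0(\cA'\otimes\cF)=\operatorname{Hom}(\cF^*,\cA').\]
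Here $\cA'$ is the modification of $\cA$ at all $r+h$ points, and $\cF$ is the modification of $C^*\otimes\cO$ at the first $r$ points.By Lemma~\ref{lem:modif} both bundles are semistable. The slopes of $\cA'$ and $\cF^*$ are $\mu$ and $r/c$. If they differ, then one of the spaces $\operatorname{Hom}(\cF^*,\cA')$ and $H^1(\cA'\otimes\cF)=\operatorname{Hom}(\cA',\cF^*)^*$ is zero. The result follows, since $\chi(\cA'\otimes\cF)=uc-r(m+c)-hc$.

If the slopes are equal, let $\gamma$ be their denominator in lowest terms. It divides $m$ and $c$. Group the summands of $\cA$ and of $C^*\otimes\cO$ into bundles of rank $\gamma$. Modify each group separately, distributing the points so that it acquires the slope of $\cA'$ or $\cF$ respectively. By Lemma~\ref{lem:modif}, the bundles $\cA'$ and $\cF^*$ become sums of stable bundles of the same rank and degree. Their determinants have the form $(\det\cA_i)(-D_i)$ and $\cO(D_j')$, where $D_i$ and $D_j'\neq0$ are sums of our general points. These determinants are different, so $\operatorname{Hom}(\cF^*,\cA')=0$.
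\end{proof}

\section{Degenerations to scrolls}\label{sec:degen}

\begin{defn}
We write $Y\dg Y_0$ if $Y_0$ is the special fibre of a smooth one-parameter family of varieties with linear systems $U^*$, whose other fibres agree with $Y$ up to an automorphism of $U$. We use the same symbol for a chain of such degenerations.
\end{defn}

Degenerations are compatible with Segre products. They can only decrease the dimension of a span of general tangent spaces and fibres.

\begin{lem}\label{lem:normal}
\begin{enumerate}
\item If $\cA_1\subset\cA$ is a subbundle with $H^1(\cA_1)=0$, then $S(\cA)\dg S(\cA_1\oplus\cA/\cA_1)$.
\item Let $Y$ contain an open subset of $\Gamma$, and let $I\subset U^*$ be the space of sections vanishing on it. Let $M$ and $\cN$ be bundles on $\Gamma$ that agree generically with $\cO_Y(1)|_\Gamma$ and with the twisted conormal bundle. Suppose that restriction and differentiation give isomorphisms $U^*/I\simeq H^0(M)$ and $I\simeq H^0(\cN)$. Then $Y\dg S(M\oplus\cN)$.
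\end{enumerate}
\end{lem}
\begin{proof}
For (1), scale the extension class by a parameter $\epsilon$; the number of sections stays constant. For (2), deform $Y$ to the normal bundle of the curve and divide the sections in $I$ by $\epsilon$.
\end{proof}

If $\dim I=m-1$ and the differentials of $I$ are generically independent, we may take $\cN$ trivial. The limit is then a \emph{cone} over $\Gamma$. Since $H^0(\cO)=H^0(\cO(z))$ for a point $z$, a cone is a split scroll with degrees $1,\dots,1,u-m+1$.

The next lemma treats the product of a cone with a projective space. It is stated in the generality needed in Section~\ref{sec:general}.

\begin{lem}\label{lem:cone}
Let $M_1\supseteq\dots\supseteq M_b$ be invertible sheaves of rational functions on $\Gamma$, of degrees $g_\beta\geq3$, and let $2\leq b_1,\dots,b_h\leq b$. Equip $\Gamma\times\mathbb A^h\times\P^{b-1}$, with coordinates $v_l$ and $y_\beta$, with the linear system
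\[\bigoplus_\beta H^0(M_\beta)\,y_\beta\ \oplus\ \bigoplus_l v_l\langle y_1,\dots,y_{b_l}\rangle.\]
This variety degenerates to a split scroll with degrees
\[g_1+b,\quad g_2-2,\quad g_3-1,\ \dots,\ g_b-1,\quad b_1,\ \dots,\ b_h.\]
\end{lem}
\begin{proof}
Fix a general point $o\in\Gamma$. Embed the curve by $v=0$ and $y_1=1$, taking for $y_\beta$, $\beta\geq2$, a function whose only pole is at $o$ and has order $\beta$. The functions $y_\beta$ define a surjection $\bigoplus M_\beta\to M_1(bo)$. Let $K$ be its kernel.

For $\beta\geq2$ the first $\beta$ summands have image $M_1(\beta o)$. So $K$ is an iterated extension of line bundles of the positive degrees $g_2-2,g_3-1,\dots,g_b-1$. Moreover, $y_1,\dots,y_{b_l}$ form a basis of $H^0(\cO(b_lo))$. Apply Lemma~\ref{lem:normal}(2) with $\cN=K\oplus\bigoplus\cO(b_lo)$, and then split $K$ by part (1).
\end{proof}

\begin{prop}\label{prop:step}
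Let $Y$ be a split scroll whose degrees are all at least $j\geq1$, one of them being at least $j+2$. Let $b\geq2$. If $j\geq2$, then $Y\times\P^{b-1}$ degenerates to a split scroll with degrees
\[jb\ \ (m-1\text{ times}),\qquad u-jm\ \ (b-1\text{ times}),\qquad u-jm+jb.\]
For $j=1$ the same holds, except that one degree $u-m$ is lowered by one and the last degree is raised by one.
\end{prop}
\begin{proof}
Write $\cA=\bigoplus L_i$ with $\deg L_m\geq j+2$. For $i<m$ choose disjoint reduced divisors $D_i$ with $\deg L_i(-D_i)=j$, and maps $L_i(-D_i)\to L_m$ that do not vanish on $D_i$. Together with the inclusions into $L_i$, these maps make $K_1=\bigoplus_{i<m}L_i(-D_i)$ a subbundle of $\cA$. The quotient is a line bundle $M_1$.

If $j=1$, Lemma~\ref{lem:normal}(1) degenerates $Y$ to a cone, and we apply Lemma~\ref{lem:cone}.

If $j\geq2$, the same construction gives a subbundle $K_2\subset\cO^b$ that is a sum of $b-1$ general line bundles of degree $-j$. Let $M_2$ be the quotient. The bundle $\cA\otimes\cO^b$ has a filtration with quotients
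\[K_1\otimes K_2,\qquad \cN=(K_1\otimes M_2)\oplus(M_1\otimes K_2),\qquad M_1\otimes M_2.\]
The first is a sum of nontrivial line bundles of degree zero, so it has no cohomology. The others are sums of line bundles of the stated degrees, which are positive. The quotients $M_1,M_2$ define a curve in $Y\times\P^{b-1}$ with twisted conormal bundle $\cN$. Lemma~\ref{lem:normal}(2) applies to this curve.
\end{proof}

We now give the starting points for this construction. From here on, $(a_1,\dots,a_l)$ denotes the Segre variety $\P^{a_1-1}\times\dots\times\P^{a_l-1}$.

\begin{prop}\label{prop:start}
\begin{enumerate}
\item The varieties $(p,q)$ with $p,q\geq3$, and $(2,2,q)$ with $q\geq2$, degenerate to cones.
\item For $q\geq4$, the variety $(2,2,q)$ degenerates to a split scroll with degrees $8,2,2,2,2,4,\dots,4$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Two coordinate points span a line on the Segre variety when their indices differ in one position. We construct a cycle of such lines through all but $m-1$ coordinate points.

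For $(p,q)$, visit $(2,1),(1,1),(1,2),(3,2),\dots,(p,2)$. Then traverse the points $(i,j)$ with $i\geq2$, $j\geq3$, row by row from row $p$ to row $2$. For $(2,2,q)$, visit
\[(2,1,1),\ (1,1,1),\ (1,2,1),\dots,(1,2,q),\ (2,2,q),\dots,(2,2,2),\ (2,1,2),\dots,(2,1,q).\]
In both cases the cycle is a linearly normal curve of arithmetic genus one. The $m-1$ omitted coordinates have independent differentials at a general point of its first line.

Smooth the cycle and extend the line bundles pulled back from the factors. On the cycle they have nonnegative degree on each component and positive total degree. Hence their $H^1$ vanishes and their sections extend. Linear normality and independence of the differentials are open conditions, so Lemma~\ref{lem:normal}(2) applies to the smoothed curve.

(2) Take general line bundles $M_1,M_2,M_3$ of degrees $2,2,4$. They map $\Gamma$ to $\P^1\times\P^1\times\P^3\subset(2,2,q)$. By the base point free pencil trick, $U^*$ surjects onto the $8$-dimensional space $H^0(M_1M_2M_3)$.

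For $i=1,2$, the kernel of $H^0(M_i)\otimes H^0(M_3)\to H^0(M_iM_3)$ is a pencil of bilinear forms. It cuts out the graph of a ruling of a smooth quadric $Q_i\subset\P^3$, and $Q_1\cap Q_2=\Gamma$. These four forms and the $q-4$ equations of $\P^3$ therefore generate the conormal bundle. Its twist is
\[\cN=M_2^{\oplus2}\oplus M_1^{\oplus2}\oplus(M_1M_2)^{\oplus(q-4)}.\]
The multilinear multiples of these generators span $H^0(\cN)$. This space has dimension $4q-8=\dim I$, so Lemma~\ref{lem:normal}(2) applies.
\end{proof}

\section{Segre varieties}\label{sec:segre}

In this section and the next, $X=(a_1,\dots,a_k)$, where $2\leq a_1\leq\dots\leq a_k=c$, $k\geq5$ and $N>55000$. Let $Y_l=(a_1,\dots,a_l)\subset\P^{u_l-1}$, of dimension $m_l$, and let $Y=Y_{k-1}$. Put
\[\rho=\up{u/n}+1,\qquad j_l=\up{\rho u_l/u}.\]
Then $j_{k-1}=\rho$ and $j_{l+1}\leq j_la_{l+1}$. Since $\rho<u/n+2$, we also have
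\begin{equation}\label{eq:j}
j_l<u_l/n+1+u_l/u.
\end{equation}

\begin{lem}\label{lem:num}
For $3\leq l\leq k-2$ we have $j_lm_l+j_{l+1}\leq u_l$.
\end{lem}
\begin{proof}
Write $x=u_l$, $M=m_l$, $t=a_l$, $w=a_{l+1}$ and $D=u/x\geq w$. Put
\[R=n-M-w=\sum_{i\geq l+2}(a_i-1)\geq w-1.\]
By \eqref{eq:j}, $j_{l+1}<xw/n+2<x/2+2$. Either $(x,M)=(8,3)$, or $x\geq12$ and $M\leq x/3$. This settles the case $j_l=1$.

Suppose that $j_l\geq2$ and that the inequality fails. Then \eqref{eq:j} gives $x/n>1-1/D$ and $xR/n<(1+1/D)M+1$. Since $R/n\geq(t-1)/(M+2t-1)$, we obtain
\begin{equation}\label{eq:fail}
R<M+1+\frac{2M+1}{D-1},\qquad x<\Big(\big(1+\tfrac1t\big)M+1\Big)\Big(2+\frac{M+1}{t-1}\Big).
\end{equation}
With $y=(m_{l-1}+1)/(t-1)$, the second inequality implies $u_{l-1}<(1+y)(3+y)$. On the other hand, $u_{l-1}\geq\max(4,t^{m_{l-1}/(t-1)})$. This leaves finitely many $Y_l$. Substituting them in \eqref{eq:fail} gives the following bounds.
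\[\begin{array}{c|ccccc}
t&2&3&4&5&6\\\hline
x\leq&64&54&64&50&36\\
M\leq&6&7&9&9&8
\end{array}\]
For $t\geq7$ only $(2,2,t)$ with $t\leq13$ remains. In all cases $x\leq64$ and $M\leq14$.

Now $N=xDc$ and $c\leq R+1$. If $D\leq50$, then \eqref{eq:fail} gives $Dc<858$, so $N<55000$. If $D>50$, then $R\leq M+1$. In particular $D\neq w$, so $R\geq2(w-1)$, and this forces $M\leq9$. Finally, $N\leq xw^{1+R/(w-1)}$. This is at most $64\cdot2^8$ for $w=2$ and at most $64\cdot3^6$ for $w\geq3$. Both values contradict $N>55000$.
\end{proof}

\begin{defn}[$Y_*$, $\nu$]
Let $Y_*$ be $(a_1,a_2)$ if $a_1\geq3$, let it be $(a_2,a_3)$ if $a_1=2<a_2$, and let it be $(2,2,a_3)$ otherwise. Denote its ambient dimension by $u_*$ and put $\nu=u/u_*$. We call $X$ \emph{thin} if $\rho\leq\nu$, or if $a_2=2$ and $a_3\geq4$.
\end{defn}

\begin{prop}\label{prop:thin}
If $X$ is thin, then it has only unbalanced defects.
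\end{prop}
\begin{proof}
We show by induction on $l\geq3$ that $Y_l$ degenerates to a split scroll with all degrees at least $j_l$ and one degree at least $j_l+2$. For $l=k-1$ we allow one degree to be $\rho-1$. The proposition then follows from \eqref{eq:mu} and Theorem~\ref{thm:scroll}.

Let $l=3$. If $a_2=2$ and $a_3\leq3$, then $j_3=1$ and we use Proposition~\ref{prop:start}(1). If $a_2=2$ and $a_3\geq4$, then $n\geq3a_3$, so $\rho<4\nu/3+2\leq2\nu$. Hence $j_3\leq2$ and we use Proposition~\ref{prop:start}(2).

Otherwise $Y_*=(p,q)$ and $Y_3=Y_*\times\P^{w-1}$ with $j_3\leq w$. Propositions~\ref{prop:start} and~\ref{prop:step} give degrees at least $\min(w,(p-1)(q-1))$, one of them at least $w+2$. This suffices if $w=2$. If $w=a_3$, then \eqref{eq:j} gives $j_3<pq/3+4/3$, so $j_3\leq(p-1)(q-1)$.

For the inductive step, combine Proposition~\ref{prop:step} with Lemma~\ref{lem:num}. When $j_l=1$ we must also check the degree $u_l-m_l-1$. If $u_l\geq12$, it is at least $j_{l+1}$, because $m_l\leq u_l/3$ and $j_{l+1}<u_l/2+2$. If $u_l=8$, it equals $4$. In that case $j_{l+1}\leq4$ for $l<k-2$, while $\rho\leq5$ for $l=k-2$.
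\end{proof}

For the other formats we need an approximate statement about $Y_{k-2}$.

\begin{lem}\label{lem:approx}
If $a_3\geq6$, then $Y_{k-2}$ is $j_{k-2}$-independent.
\end{lem}
\begin{proof}
By Lemmas~\ref{lem:split}(1) and~\ref{lem:num}, it is enough to show that $Y_3=(p,q,t)$ is $j$-independent for $j=j_3$. Put $\xi=pq/n$. We have $n\geq p+q+3t-4$ and $j<\xi t+1+1/t$. In particular $j<pq/3+7/6$, so $p+q-2+j\leq pq$. If $j\leq t$, Lemma~\ref{lem:split}(1) now gives the claim.

Let $j>t$. Then $\xi>1-1/t^2$, which forces $p\geq4$, and hence $\xi\leq p/4$. Put $h=\up{j/(t-1)}$. We claim that
\begin{equation}\label{eq:h}
2h\leq p,\qquad j+h(p+q-2)\leq pq.
\end{equation}
The second inequality follows from
\[(h-\xi)(p+q-2)+1/t\leq\xi(2t-2).\]
If $h\geq3$, then $(h-1)(t-1)<\xi t+1/t$ gives $2\xi>h+1/t$, and both claims follow. If $h=2$ and $p+q<2t$, the last display follows from $\xi>1-1/t^2$. If $h=2$ and $p=q=t$, then \eqref{eq:h} follows from $6t-6\leq t^2$.

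Split the third factor into planes and at most one line, and put at most $2h$ of the $j$ points in each plane. By Lemma~\ref{lem:split} and \eqref{eq:h}, it remains to find $2h$ tangent spaces and $pq-h(p+q)$ fibres of $(p,q,2)$ that are independent.

Take the points $e_i\otimes f_i\otimes v_i$, $i\leq2h$, where $e_i,f_i$ are basis vectors and the $v_i$ are pairwise independent. Take the fibres over
\[e_\alpha\otimes f_\beta,\qquad (e_{2i-1}+e_{2i})\otimes f_\beta,\qquad e_\alpha\otimes(f_{2i-1}+f_{2i}),\qquad \alpha,\beta>2h,\ i\leq h.\]
The tangent spaces contain the block in which both indices are at most $2h$. Together with the fibres they span the other three blocks. The dimensions add up to $2pq$, so the sum is direct.
\end{proof}

\section{Moving conditions between layers}\label{sec:transfer}

Assume now that $X$ is not thin. We split $C$ into lines. The layers then receive tangent conditions in multiples of $m$, so they cannot all be filled exactly. We correct this by placing a few points in special position.

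Put $b=a_{k-1}$ and $t=a_{k-2}$. Let $Z=Y_{k-2}\subset\P(A)$, let $d=\dim Z$, and put $\alpha=(\dim A)/n$. Thus $m=d+b-1$. We distinguish Case II, in which $k=5$ and $a_1=2$, from Case I, which comprises all other formats.

\begin{lem}\label{lem:sizes}
We have $r\geq(\nu-1)c$, and $Y_*=(p,q)$ with $3\leq p\leq q$ and $q\geq6$. In Case I,
\[\nu\geq m+3,\qquad \alpha(c-1)\geq d+7k-5,\qquad \alpha(b+c-2-n/t)\geq\tfrac{13}6d+b+2k+1.\]
In Case II we have $q\geq8$, $b\geq9$ and $\alpha(c-1)\geq\max(28,\ p+q+9)$.
\end{lem}
\begin{proof}
Since $\rho>\nu$, we have $u/n>\nu-1$. Hence $r\geq(\nu-1)c$, $\alpha>(\nu-1)/b$ and $n<u_*\nu/(\nu-1)$.

Suppose that all entries of $Y_*$ are at most $5$. Then $u_*\leq25$ and $c<50$, so $N=u_*\nu c$ forces $\nu>44$, and therefore $n\leq u_*$. For $Y_*=(2,2,a_3)$ with $a_3\leq3$ this gives $N\leq2^{11}$. For $Y_*=(p,q)$ it gives $N\leq2pq\cdot q^{p-1}\leq31250$. Both are impossible, so $Y_*=(p,q)$ with $q\geq6$.

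\emph{Case I.} Here $\nu/b\geq t$ for $k=5$, and $\nu/b\geq2\cdot6^{k-6}t$ for $k\geq6$. Also $\alpha>\nu/b-1/6$ and $d\leq(k-2)(t-1)$. From $N>55000$ we get $b+c\geq18$ for $k=5$, and $b+c\geq13$ for $k=6$. Further, $p+(k-2)(q-1)\leq n\leq pq+1$, so $k-2\leq p\leq b$. It follows that
\[b+c-2-n/t\ \geq\ \tfrac56(b+c-k+1)-1\ \geq\ c/2.\]
The three inequalities now follow by substitution, using $t\geq6$. For $k=5$ and $k=6$, use the middle expression in the last display.

\emph{Case II.} Here $X=(2,p,q,b,c)$ and $\nu=2b$. If $q\leq7$, the bound on $n$ gives $b+c\leq41$, so $N\leq41160$. If $b=8$, it gives $c\leq46$, so $N\leq47104$. Hence $q\geq8$ and $b\geq9$. From $\alpha>2-1/b$ and $\alpha=2pq/n$ we get
\[\alpha(c-1)>\tfrac{17}9(c-1),\qquad \alpha(c-1)>\tfrac12p(q-1).\]
The first bound exceeds $28$ if $c\geq16$. If $c\leq15$, then $pq>122$ and the second bound does. It remains to consider $p+q\geq20$. If $p\geq5$, the second bound is at least $p+q+9$. If $p\leq4$, then $N\leq8c^3$ gives $c\geq20$, and the first bound is at least $c+13\geq p+q+9$.
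\end{proof}

\begin{lem}\label{lem:round}
Let $T$ objects be divided into groups of size at most three. Let $\delta_\beta\geq0$ be integers with sum $\delta>0$ and $3\delta_\beta\leq\delta$. The objects can be distributed among boxes so that members of a group go to distinct boxes, and box $\beta$ receives $\down{T\delta_\beta/\delta}$ or $\up{T\delta_\beta/\delta}$ objects.
\end{lem}
\begin{proof}
Send the amount $|G|\delta_\beta/\delta\leq1$ from each group $G$ to box $\beta$. This is a fractional flow satisfying all the bounds. The bounds are integers, so there is an integral flow that satisfies them too.
\end{proof}

\begin{defn}[Clusters]
Let $L=z'\otimes D\subset A$, where $z'\in Y_{k-3}$ is general and $D$ is a general subspace of dimension $h\in\{2,3\}$ of the last factor of $Z$. A \emph{cluster} consists of points $z_i\otimes b_i\in Y$, $1\leq i\leq h$, where the $z_i$ form a general basis of $L$ and the $b_i$ are general. Its \emph{weight} is $h(h-1)$. A cluster with $h=2$ may also have a \emph{helper} $(z_1+z_2)\otimes b_0$, with $b_0$ general. Its weight is then $3$.
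\end{defn}

\begin{prop}\label{prop:thick}
If $X$ is not thin, then it has only unbalanced defects.
\end{prop}
\begin{proof}
\emph{Step 1: the configuration.} For $0\leq\gamma\leq c$ put $\Lambda_\gamma=\up{\gamma rm/c}$. Put $S_0=0$, $S_c=r$, and $S_\gamma=\up{\gamma r/c+2/m}$ for $0<\gamma<c$. Define
\[s_\gamma=S_\gamma-S_{\gamma-1},\qquad f_\gamma=mS_\gamma-\Lambda_\gamma,\qquad \lambda_\gamma=\Lambda_\gamma-\Lambda_{\gamma-1}=ms_\gamma-f_\gamma+f_{\gamma-1}.\]
Then $f_0=f_c=0$, and $2\leq f_\gamma\leq m+1$ otherwise. Each $\lambda_\gamma$ is $rm/c$ rounded up or down. Moreover $s_\gamma\leq\rho$ for all $\gamma$, $s_\gamma\geq\nu-1$ for $\gamma<c$, and $s_c\geq\nu-2$.

Assign $s_\gamma$ points to layer $\gamma$. Among them form clusters of total weight $f_\gamma$, with at most one helper. This helper is one of the points assigned to layer $\gamma-1$, taken modulo $c$. All remaining points are general.

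In Case I use only $h=2$, which takes at most $m+1$ points of the layer. In Case II write $f_\gamma=6i+f'$ with $f'\in\{0,2,3,4,5,7\}$, and use $i$ clusters with $h=3$. This takes at most $m/2+3\leq3b/2+2$ points. By Lemma~\ref{lem:sizes}, in both cases one point is left to serve as a helper.

\emph{Step 2: the limit.} Let $e_1,\dots,e_c$ be a basis of $C$. To a point of layer $\gamma$ attach the vector $e_\gamma$. For the $h$ points of a cluster attach instead $v_i=e_\gamma+\epsilon\eta_ie_{\gamma+1}$, with distinct scalars $\eta_i$.

For $i\neq j$ the vector $z_j\otimes b_i$ is tangent to $Y$ at both cluster points $i$ and $j$. So the sum of the tangent spaces of $X$ contains $z_j\otimes b_i\otimes(v_i-v_j)$. If there is a helper, the sum contains $z_1\otimes b_0\otimes v_1$, $z_2\otimes b_0\otimes v_2$ and the fibre of the helper. Hence it contains $z_1\otimes b_0\otimes(v_1-v_2)$.

As $\epsilon\to0$, the limit of the sum therefore contains $\bigoplus U_\gamma\otimes e_\gamma$, where $U_\gamma\subset U$ is spanned by:
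\begin{itemize}
\item all $r$ points;
\item the tangent spaces at the points of layer $\gamma$;
\item the spaces $L\otimes b_i$ for the clusters of layer $\gamma-1$, including $i=0$ if there is a helper.
\end{itemize}
It suffices to show that $\dim U_\gamma\geq\min(u,r+\lambda_\gamma)$. Indeed, the numbers $r+\lambda_\gamma$ differ by at most one and have sum $rn$, so these bounds add up to $\min(N,rn)$. Each bound is an open condition on an irreducible family, so we may fix $\gamma$.

\emph{Step 3: splitting the next factor.} Specialize the last factor of every point of $Y$ to one of $b$ basis vectors, which we call \emph{boxes}. The points of a cluster, including its helper, will go to distinct boxes.

Distribute the points of layer $\gamma$ cyclically, beginning with the clusters. Each box receives at most $\sigma=j_{k-2}<\alpha+1+1/b$ of them. Distribute the points of the clusters of layer $\gamma-1$ cyclically as well. If layer $\gamma$ contains a helper, put its two companions in two other boxes. A helper of a cluster of layer $\gamma$ already lies in the sum of the tangent spaces and contributes nothing. We call all other points \emph{free}.

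Now $U_\gamma$ is a direct sum of subspaces of $A$, one for each box. Each of them is spanned by tangent spaces of $Z$, spaces of type $L$, and points of $Z$. These objects are general and are chosen independently, because every cluster contributes at most one object to a box:
\begin{itemize}
\item a cluster of layer $\gamma$ gives $T_{z_i}\supset L$ in the box of its $i$-th point, and $L$ in the other boxes;
\item any other point $z\otimes b'$ of layer $\gamma$ gives $T_z$ in its box and $z$ in the others, except that a helper and a companion together give $L$;
\item a cluster of layer $\gamma-1$ gives $L$ in the box of each of its points;
\item a free point gives one point of $Z$ in its box.
\end{itemize}
The dimensions of all these objects add up to $r+ms_\gamma-f_\gamma+f_{\gamma-1}=r+\lambda_\gamma$.

\emph{Step 4: counting.} Let $\delta_\beta$ be $\dim A$ minus the total dimension of the objects in box $\beta$, not counting free points. Let $\bar\delta$ be the average of the $\delta_\beta$, and let $\Delta$ be their largest difference. We use $\dim A=\alpha(d+b+c-1)$ and $\rho<\alpha b+2$.

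In Case I, a box contains at most $k-1$ cluster points from each of the layers $\gamma$ and $\gamma-1$. Hence
\[\Delta\leq d+3k-2,\qquad \bar\delta>\alpha(c-1)-2d/b-2k-1\geq\alpha(c-1)-4k+3.\]
By Lemma~\ref{lem:sizes}, $\bar\delta\geq\Delta$. Since $b\geq6$, we obtain $0\leq3\delta_\beta\leq b\bar\delta$.

In Case II, a box contains at most two cluster points from each of these layers. Hence
\[\Delta\leq d+11,\qquad \delta_\beta>\alpha(c-1)-(1+1/b)d-9>-1,\qquad \bar\delta>\alpha(c-1)-13\geq15.\]
Since $d\leq2b-1$ and $b\geq9$, we have $(b-3)\bar\delta\geq3\Delta$. Again $0\leq3\delta_\beta\leq b\bar\delta$.

By Lemma~\ref{lem:round}, the free points can be distributed so that either every box receives at most $\delta_\beta$ of them, or every box receives at least $\delta_\beta$. It remains to show that in each box the tangent spaces and the spaces $L$ are independent.

\emph{Step 5: independence.} In Case I the tangent spaces are independent by Lemma~\ref{lem:approx}. The space $A$ is spanned by $\alpha n/t$ general fibres of $Z\to Y_{k-3}$. So in any quotient of $A$ of dimension greater than $\alpha n/t$, a general fibre has image of dimension at least two, and a general $L$ maps injectively. The spaces $L$ in a box have total dimension at most $m+2k+1$. We can therefore add them one at a time, since Lemma~\ref{lem:sizes} gives
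\[\alpha n-\sigma(d+1)-(m+2k+1)\ \geq\ \alpha n/t-1.\]

In Case II we have $Z=(2,p,q)$. The bounds $\alpha<2p/3$ and $\alpha\leq q^2/(2q-1)$ give $\sigma\leq\min(p,q-3)$. Split the last factor of $Z$ into $q$ lines, and put the $\sigma'\leq\sigma$ points of tangency in distinct layers. They leave codimension $p-\sigma'$ in those layers and $2p-\sigma'$ in the others, of which there are at least three.

Specialize each $L=z'\otimes D$ by taking $D$ to be a coordinate subspace. It then gives general points in distinct layers. Since $\delta_\beta\geq0$, Lemma~\ref{lem:round} lets us do this without overfilling any layer.
\end{proof}

Propositions~\ref{prop:thin} and~\ref{prop:thick} together give the following.

\begin{thm}\label{thm:segre}
Let $2\leq a_1\leq\dots\leq a_k=c$, where $k\geq5$ and $\prod a_i>55000$. Over any algebraically closed field, the dimensions of the secant varieties of $\P^{a_1-1}\times\dots\times\P^{a_k-1}$ are given by \eqref{eq:formula}.\hfill$\square$
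\end{thm}

\section{Generalization to arbitrary varieties}\label{sec:general}

We now work over $\C$. An arbitrary variety need not contain lines or elliptic curves. We will find the elliptic curve in a toric variety built from jets at one point.

\subsection{The product theorem}

\begin{thm}\label{thm:product}
Let $Z\subset\P^{e-1}$ be an irreducible nondegenerate variety of dimension $d\geq2$, and let $2\leq a\leq b\leq c$. Put
\[m=d+a+b-2,\qquad n=m+c,\qquad \kappa=\up{m/c},\qquad \tau=\up{e/n}.\]
Assume that $b\geq8\kappa$, that $be\geq300\kappa^2m$, and that $Z$ is $(\tau+3)$-independent. Then the dimensions of the secant varieties of $Z\times\P^{a-1}\times\P^{b-1}\times\P^{c-1}$ are given by \eqref{eq:formula}, with $u=eab$.
\end{thm}

If $d\leq b$, then $m\leq3b$ and $\kappa\leq3$. This gives the form stated in the introduction.

\begin{proof}
Let $Y=Z\times\P^{a-1}\times\P^{b-1}$, and let $r$ and $\mu$ be as in \eqref{eq:mu}.

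\emph{Step 1: shortening the last factor.} For $s\leq r$, let $H(c',s)$ be the statement that $s$ general tangent spaces and $r-s$ general fibres of $Y\times\P^{c'-1}$ span a space of dimension $\min(uc',rc'+sm)$. We need $H(c,r)$.

If $c\geq2m$, write $c=c_0+jm$ with $m\leq c_0<2m$. Then $r\geq\mu c_0$ by \eqref{eq:mu}. By Lemma~\ref{lem:split}, $H(c,r)$ follows from $H(m,\mu m)$, $H(c_0,\down{\mu c_0})$ and $H(c_0,\up{\mu c_0})$. So in all cases it suffices to prove $H(c',s)$ when
\[m/\kappa\leq c'<2m,\qquad s\geq c',\qquad |s-\mu c'|\leq3.\]

Put $J=6\kappa+1$ and $q=\max(0,\down\mu-J+1)$. Let $\mu'=\mu-q<J$ and $s'=s-qc'\geq c'$. Define
\[u_0=(J+5)b+(J+1)(d+a-4),\qquad u'=\max(u_0,\ \mu'm+s'),\qquad h=u'-\mu'm-s'.\]
If $q>0$, then $\mu'm+s'\geq(J+5)m-3\geq u_0$, so $h=0$. Write
\[u'=(g+2)b+b'+(J+1)(d+a-4),\qquad 0\leq b'<b.\]
Then $J+3\leq g\leq21\kappa m/b$.

\emph{Step 2: a toric model.} Take local coordinates $t,w_1,\dots,w_{d-1}$ at a point $o\in Z$, to be specified in Step 4. Take affine coordinates $x=x_1,\dots,x_{a-1}$ on $\P^{a-1}$, and $y_1=1,y_2,\dots,y_b$ on $\P^{b-1}$. Let $v_l$ run through the $d+a-4$ variables $w_i,x_i$ with $i\geq2$.

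Let $p_0,p_1,\dots$ be the sequence $1,x,t,tx,t^2,t^2x,\dots$. Let $R$ be the following set of $u'$ monomials:
\[\{p_0,\dots,p_{g-1},w_1,w_1x\}\,y_\beta\ \ (\beta\leq b),\qquad p_gy_\beta\ \ (\beta\leq b'),\qquad v_ly_\beta\ \ (\beta\leq J+1).\]
They define a toric variety $Y_R$ of dimension $m$. We show that $Y_R$ degenerates to a split scroll with all degrees at least $J+1$.

Let $F$ be a general linear combination of $p_0,\dots,p_5$, and let $\Gamma$ be the smooth plane cubic $tx^2=F$. On $\Gamma$ the functions $t$ and $x$ have two simple poles each, and they share exactly one pole. The $p_i$ are linearly independent on $\Gamma$. It follows that for $i\geq2$ the functions $p_0,\dots,p_{i-1}$ form a basis of a complete linear system of degree $i$.

In the span of $R$ we may replace $w_1$ and $w_1x$ by
\[f_1=w_1-tx,\qquad f_2=w_1x-F.\]
These two functions cut out a copy of $\Gamma$ transversally in the space with coordinates $t,x,w_1$. Deform this space to the normal bundle of $\Gamma$, dividing $f_1$ and $f_2$ by the parameter. The limit of $Y_R$ is a variety as in Lemma~\ref{lem:cone}, with $g_\beta\in\{g,g+1\}$ and $b_l\in\{b,J+1\}$. That lemma gives the required scroll.

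By Theorem~\ref{thm:scroll}, $s'$ general tangent spaces and $h$ general fibres of $Y_R\times\P^{c'-1}$ span a space of the expected dimension.

\emph{Step 3: separating the model.} Give $t,x,w_1$ the weights $2,1,g-\frac32$. Give $y_\beta$ the weight $(\beta-1)\eta$, where $\eta>0$ is small. Put $\theta=g+(b'-\frac12)\eta$, and give each $v_l$ the weight $\theta-(J+\frac12)\eta$.

The Taylor series of a section in $U^*$ involves only monomials that are at most linear in the $x_i$ and at most linear in the $y_\beta$. Among these, the monomials in $R$ have weight less than $\theta$, and all others have weight greater than $\theta$. Let $S\subset U$ be spanned by the functionals that extract the coefficients of the monomials in $R$. In Step 4 we prove:
\begin{itemize}
\item[$(*)$] $\dim S=u'$, and the sum of $S$ and $q$ general tangent spaces of $Y$ is direct.
\end{itemize}

Assume $(*)$. Choose sections dual to the coefficient functionals, and divide the section belonging to a monomial of weight $\omega$ by $\epsilon^\omega$. Divide the sections in $S^\perp$ by $\epsilon^\theta$.

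Move $s'$ points of tangency and $h$ fibres to the origin, multiplying each coordinate of weight $\omega$ by $\epsilon^\omega$. There are enough fibres, since $h>0$ implies $q=0$ and $h\leq u-\mu m-s=r-s$. As $\epsilon\to0$, these points give the configuration of Step 2 in $S\otimes\C^{c'}$.

Keep the other points fixed and multiply their conditions by $\epsilon^\theta$. They give $qc'$ tangent spaces and $r-s-h$ fibres in the complementary space $(U/S)\otimes\C^{c'}$. We have
\[u-u'=qm+qc'+(r-s-h).\]
Put $q$ of these points in each of $c'$ layers. By $(*)$ and Lemma~\ref{lem:split}, the tangent spaces and fibres are independent and fill $(U/S)\otimes\C^{c'}$. Together with Step 2 this proves $H(c',s)$.

\emph{Step 4: proof of $(*)$.} Put $\alpha=ea/n$ and $\sigma=\up\alpha$. Then $q\leq\alpha b$ and $\tau\leq\sigma\leq\tau a$. We first check two inequalities:
\begin{equation}\label{eq:room}
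(\tau+1)d+\sigma+g/2\leq e,\qquad (\sigma+1)(d+a-1)+q+g\leq ea.
\end{equation}
We use $n\leq2\kappa c$, $c\geq8$ and $e\geq(\tau+3)(d+1)$.

The number $e-(\tau+1)d$ is at least $2d$ and at least $e(n-d)/n-2d$. So it is at least their mean, $e(n-d)/(2n)$. After subtracting $\sigma$ there remains at least $e(c-2)/(2n)-1\geq g/2$.

Similarly, $ea-(\sigma+1)d$ is at least $5d$ and at least $\alpha(n-d)-2d$. So it is at least $\frac57\alpha(n-d)$. After subtracting $(\sigma+1)(a-1)+q$ there remains at least
\[\tfrac17\alpha(c-3)-2a\ \geq\ 13a\kappa m/b-2a\ \geq\ g.\]
This proves \eqref{eq:room}.

Project $Z$ from $\tau$ general tangent spaces. The image has dimension $d$, because $Z$ is $(\tau+1)$-independent. Choose general affine linear functions $w_1,\dots,w_{d-1}$ on the target. They cut out an irreducible curve that spans its linear section. Let $o$ lie over a general point of this curve, and let $t$ be a parameter along it. We trivialize $\cO_Z(1)$ by the common denominator of the $w_i$.

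At a general point of a curve in characteristic zero, the vanishing orders of a linear system are consecutive. So, by \eqref{eq:room}, the coefficient functionals of $t^i$ for $i\leq g/2$ and of $w_1,\dots,w_{d-1}$ are independent modulo $\tau$ general tangent spaces. Let $\Sigma\subset\C^e$ be their span.

The space $S$ is graded by the bases of $\C^a$ and $\C^b$, and each graded piece is spanned by some of these functionals. Hence $\dim S=u'$. Now apply Lemma~\ref{lem:split} twice.

First put at most $\sigma$ of the $q$ points in each layer for $\C^b$. The part of $S$ in such a layer has dimension at most $g+d+a-1$. By the second inequality in \eqref{eq:room}, there is room for the points coming from the other layers. Then put at most $\tau$ of these $\sigma$ points in each layer for $\C^a$. There the tangent spaces are independent of $\Sigma$, and by the first inequality there is room for the other points. This proves $(*)$.
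\end{proof}

\subsection{Rank and identifiability}

The hypothesis on $Z$ follows from known results in many cases.

\begin{cor}\label{cor:examples}
Let $Z\subset\P^{e-1}$ be irreducible and nondegenerate, with $d\geq2$ and $e\geq8100$. Let $2\leq a\leq b\leq c$ and $b\geq\max(24,d)$. Then $Z\times\P^{a-1}\times\P^{b-1}\times\P^{c-1}$ has only unbalanced defects in each of the following cases:
\begin{enumerate}
\item $Z$ is not defective and $e\geq8(d+1)$;
\item $Z$ is invariant under a group acting irreducibly on $\C^e$, and $e\geq2(d+1)(d+5)$.
\end{enumerate}
\end{cor}
\begin{proof}
We have $n\geq2(d+1)$, so $\tau+3<e/(2d+2)+4$. In case (1) this is at most $e/(d+1)$, and Terracini's lemma shows that $Z$ is $(\tau+3)$-independent. In case (2), \cite[Theorem 1.1]{BC} states that $Z$ is $s$-independent for $s\leq e/(d+1)-(d+1)$, and $\tau+3$ lies in this range.
\end{proof}

Examples of non-defective $Z$ are the Veronese varieties of degree at least three with $e\geq8100$ \cite{AH}, and the Segre--Veronese varieties with at least two factors and all degrees at least three \cite{ABGO}.

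\begin{cor}\label{cor:rank}
Let $X$ be a complex variety as in Theorem~\ref{thm:segre} or Theorem~\ref{thm:product}, and suppose that $c\leq u-m+1$. Then the generic rank with respect to $X$ is $\up{N/n}$. For $r\leq\down{N/n}-1$, a general point of $\sigma_r(X)$ has a unique decomposition into $r$ points of $X$.
\end{cor}
\begin{proof}
The first statement is contained in \eqref{eq:formula}. For the second we use \cite[Theorem 1.5]{MM}: if $(r+1)n\leq N$, if $\sigma_{r+1}(X)$ has the expected dimension, and if the Gauss map of $X$ is nondegenerate, then $X$ is $r$-identifiable. The last condition holds because the space $T_y\otimes v+y\otimes C$ determines the point $y\otimes v$.
\end{proof}

\end{document}
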